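\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}

\title[Sobolev norms for energy critical NLS]{Growth of higher Sobolev norms for energy critical NLS on tori: arbitrary energy and the Diophantine dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

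\begin{document}

\begin{abstract}
We study the defocusing quintic Schr\"odinger equation on rectangular tori $\T^3_\lambda$, with no restriction on the size of the energy. For each $s>1$, the estimate $\|u(t)\|_{H^s}\ls\|u(0)\|_{H^s}+|t|^{A(s-1)}$ holds for some $A$ if and only if $\lambda$ is Diophantine. For almost every torus, any $A>9/4$ is admissible. On the remaining tori, which include the rational ones, the estimate fails at arbitrarily small energy, but the $H^s$ norm still grows no faster than $\exp(C|t|^{4/7})$.
\end{abstract}

\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=|u|^4u
\end{equation}
on the torus $\T^3_\lambda=\prod_{j=1}^3\R/(\lambda_j\Z)$. It is critical with respect to the conserved energy
\[E[u]=\int_{\T^3_\lambda}\Big(\frac12|\nabla u|^2+\frac16|u|^6\Big)\,dx,\]
and it is globally well-posed in $H^1$ for data of any size \cite{HTT,IP,Str}. For $s>1$, iteration of the local theory gives an exponential bound for $\|u(t)\|_{H^s}$. Deng \cite{D} proved the estimate
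\begin{equation}\label{poly}
\|u(t)\|_{H^s}\ls\|u(0)\|_{H^s}+|t|^{A(s-1)}
\end{equation}
with $A=300$, for almost every $\lambda$ and sufficiently small energy. He asked whether it remains true for large energy, and whether it holds on rational tori. We answer both questions.

Let $\|\theta\|_\Z$ be the distance from $\theta$ to $\Z$. We call $\lambda$ \emph{Diophantine of type} $\nu\geq1$ if, for some $c>0$,
\[\|n\lambda_1^2/\lambda_2^2\|_\Z+\|n\lambda_1^2/\lambda_3^2\|_\Z\geq cn^{-\nu}\qquad\text{for all integers }n\geq1,\]
and \emph{Diophantine} if this holds for some $\nu$.

\begin{thm}\label{main}
Let $s>1$, $E_0>0$ and $\nu\geq1$. Assume one of the following.
\begin{enumerate}
\item $\lambda$ is Diophantine of type $\nu$, and $A>9\nu/2$.
\item For some $i\neq j$ and $c>0$ one has $\|n\lambda_i^2/\lambda_j^2\|_\Z\geq cn^{-\nu}$ for all $n\geq1$, and $A>9\nu/4$.
\end{enumerate}
Then every solution of \eqref{nls} with $E[u]\leq E_0$ and $u(0)\in H^s$ satisfies \eqref{poly} for all $t\in\R$, with a constant depending only on $\lambda,s,A,E_0$. In particular, for almost every $\lambda$, \eqref{poly} holds for all $A>9/4$ and all energies.
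\end{thm}

The arithmetic hypothesis cannot be weakened.

\begin{thm}\label{fail}
Suppose $\lambda$ is not Diophantine, for example $\lambda=(1,1,1)$. For every $s>1$ and $A>0$ there are smooth solutions $u_j$ of \eqref{nls} and times $t_j>0$ such that
\[E[u_j]\to0,\qquad\frac{\|u_j(t_j)\|_{H^s}}{\|u_j(0)\|_{H^s}+t_j^A}\to\infty.\]
\end{thm}

Nevertheless, exponential growth does not occur on any torus.

\begin{thm}\label{all}
Let $\lambda$ be arbitrary, $s>1$ and $E_0>0$. There is $C=C(\lambda,s,E_0)$ such that every solution of \eqref{nls} with $E[u]\leq E_0$ and $u(0)\in H^s$ satisfies
\[\|u(t)\|_{H^s}\leq C\big(1+\|u(0)\|_{H^s}\big)\exp\big(C|t|^{4/7}\big),\qquad t\in\R.\]
\end{thm}

\begin{rem}
By Roth's theorem, every $A>9/4$ is admissible as soon as one ratio $\lambda_i^2/\lambda_j^2$ is an irrational algebraic number. An example is $\lambda=(1,1,\sqrt[4]2)$.
\end{rem}

\begin{rem}
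Two questions remain open. We do not claim that the exponents $9/4$ and $4/7$ are optimal. Also, Theorem \ref{fail} disproves the uniform estimate \eqref{poly} by means of a sequence of solutions. It does not decide whether a single solution on a rational torus can grow faster than every power of $t$.
\end{rem}

\subsection{Background and main ideas}
Polynomial bounds for energy subcritical equations go back to Bourgain \cite{B2} and Staffilani \cite{Sta}; for irrational tori see Deng and Germain \cite{DG}. These arguments gain a negative power of the frequency on each unit time interval, and such a gain is not available for \eqref{nls}. Deng \cite{D} replaced it by the long-time Strichartz estimates of \cite{DGG}, which he transferred to the nonlinear flow by a bootstrap that needs small energy. Zhu \cite{Z} recently obtained the four-dimensional analogue, again for small energy and generic tori. In the other direction, norm inflation on square tori over long times was found in \cite{CKSTT2,HP}, and unbounded orbits of the cubic equation in \cite{Ch}.

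For Theorem \ref{main} we keep the outline of \cite{D}: the $I$-method \cite{CKSTT1} reduces the problem to showing that the solution rarely concentrates at high frequency, and the mean of $|u|^4$ is removed by a phase. As in \cite{Z}, the linear flow is measured in $\ell^2$ over unit time intervals. The new step is to test the equation against the Schr\"odinger kernel. The distant past then contributes a negative power of the frequency, however large the solution is. The recent past contributes a linear Volterra term with short memory, which Gronwall's inequality handles without smallness.

Theorem \ref{all} rests on conservation of mass. Energy that moves to high frequency must leave its mass behind, and this costs some energy in every octave. A related observation excludes rapid cascades on $\R^3$ \cite{KV1}. Here it takes the form of an inequality resembling $|\partial_t\E|\ls|L\partial_L\E|^{7/4}$ for the energy $\E$ above frequency $L$, to which we apply a comparison principle.

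For Theorem \ref{fail} we use data that refocus at rational times and are most concentrated in the $x_1$ direction. They follow the one-dimensional quintic continuous resonant equation, which belongs to the family introduced in \cite{FGH,BGHS} and was studied by Fennell \cite{Fe}. We show that in this equation a small wave packet orbits a Gaussian in phase space. A quarter turn converts a large distance into a large frequency.

\subsection{Notations}
We write $F(u)=|u|^4u$, $e(\theta)=e^{2\pi i\theta}$ and $\la f,g\ra=\int f\bar g$. The norms of $L^r(\T^3_\lambda)$ and $L^r(J\times\T^3_\lambda)$ are $\|\cdot\|_r$ and $\|\cdot\|_{r,J}$. Frequencies $\xi$ lie in $\Gamma=\prod_j(2\pi/\lambda_j)\Z$, and $\beta_j=2\pi\lambda_j^{-2}$. Implicit constants may depend on $\lambda,s,E_0$ and on fixed exponents.

Sums over $K,L,M$ run over dyadic numbers $\geq1$. Fix a smooth, radial, radially nonincreasing $\varphi$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The operator $P_{\leq K}$ has symbol $\varphi(\xi/K)$ if $K\geq1$ and is zero if $K<1$. We set $P_K=P_{\leq K}-P_{\leq K/2}$ and $P_{>K}=1-P_{\leq K}$. For a solution $u$ and an interval $J$, put
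\begin{gather*}
a(t)=\|u(t)\|_\infty,\qquad z_K(t)=K^{-1/2}\|P_Ku(t)\|_\infty,\\
y_K(t)=K\|P_{>K/64}u(t)\|_2,\qquad c_K=c_K(J)=\sup_{t\in J}y_K(t).
\end{gather*}
By time reversal we only consider $t\geq0$.

\subsection{Plan of the paper}
Section \ref{prep} contains the kernel estimates and the local theory. Theorems \ref{main} and \ref{all} are proved in Section \ref{upper}, and Theorem \ref{fail} in Section \ref{lower}.

\section{Preparations}\label{prep}

\subsection{Linear estimates}
For $|J|\leq2$ and $10/3<r\leq\infty$ we have, by \cite{BD,KV2},
\begin{equation}\label{str}
\|e^{it\Delta}P_Kf\|_{r,J}\ls K^{\frac32-\frac5r}\|P_Kf\|_2.
\end{equation}
For real $M\geq1$ define
\[k_M(\theta)=\max_{q\in\Z,\,q\geq1}\big(q+M^2\|q\theta\|_\Z\big)^{-1/2},\qquad\kappa_M(t)=\prod_{j=1}^3k_M(\beta_jt).\]
The function $k_M$ is nonincreasing in $M$ and changes by a bounded factor on intervals of length $O(M^{-2})$. Dirichlet's lemma gives $(2M)^{-1/2}\leq k_M\leq1$. The set $\{\theta\in[0,1]:k_M\geq\eta\}$ has measure $O(\eta^{-4}M^{-2})$, so
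\begin{equation}\label{k4}
\int_0^1k_M^4\,d\theta\ls M^{-2}\log(2M).
\end{equation}

Weyl's bound (\cite[Lemma 3.18]{B1}, \cite[Lemma 2.2]{KV2}), combined with Dirichlet's lemma, states that $|\sum_n\chi(n/M)e(nx-n^2\theta)|\ls Mk_M(\theta)$ for a fixed bump function $\chi$. A Schwartz function $\phi$ on $\R^3$ is an absolutely convergent superposition of translated and modulated tensor products of such bumps. Modulations and integer translations only shift $x$. Hence, uniformly in $x,\zeta\in\R^3$ and in $\phi$ from a bounded set of Schwartz functions,
\begin{equation}\label{weyl}
\bigg|\sum_{n\in\Z^3}\phi\Big(\Big(\frac{n_j-\zeta_j}{M_j}\Big)_{j}\Big)\,e\Big(n\cdot x-\sum_j\theta_jn_j^2\Big)\bigg|\ls\prod_{j=1}^3M_jk_{M_j}(\theta_j).
\end{equation}

\begin{lem}\label{kernel}
Let $0<\delta<1/(4\nu)$ in case (1) of Theorem \ref{main}, and $0<\delta<1/(2\nu)$ in case (2). For each $\tau\in(0,1]$ there are functions $\kappa_M^*\geq0$ such that
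\begin{equation}\label{split}
\kappa_M(t)\leq C\la M^2t\ra^{-3/2}\mathbf 1_{|t|\leq\tau}+\kappa^*_M(t),
\end{equation}
with $C$ independent of $\tau$, and such that for all $T\geq1$ and $\epsilon>0$,
\begin{equation}\label{far}
\sum_{|m|\leq T}\Big(M\|\kappa_M^*\|_{L^2[m,m+1]}+\|\kappa_M^*\|_{L^\infty[m,m+1]}\Big)\ls_{\tau,\epsilon}T^{1+\epsilon}M^{-\delta}.
\end{equation}
\end{lem}

\begin{proof}
Let $C_0=1+2/\min_j\beta_j$. If $|\theta|\ls1/M$, then each $q$ satisfies either $\|q\theta\|_\Z=q|\theta|$ or $q\gtrsim M$. Thus $\kappa_M(t)\ls\la M^2t\ra^{-3/2}$ for $|t|\leq2C_0/M$. We take $\kappa_M^*=\kappa_M\mathbf 1_{|t|>2C_0/M}$ if $M>2C_0/\tau$, and $\kappa_M^*=\kappa_M$ otherwise. Since $\kappa_M$ varies slowly at scale $M^{-2}$, \eqref{far} follows by Cauchy--Schwarz from
\begin{equation}\label{L2}
\int_{\mathcal A}\kappa_M^2\,dt\ls T^{1+\epsilon}M^{-2-2\delta},\qquad\mathcal A=\{C_0/M\leq|t|\leq T\}.
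\end{equation}

By hypothesis there are a set $S\subset\{1,2,3\}$ and an index $i\in S$ with $\max_{j\in S}\|n\beta_j/\beta_i\|_\Z\gtrsim n^{-\nu}$. Here $|S|=3$ in case (1) and $|S|=2$ in case (2). We claim that
\begin{equation}\label{L4}
\int_{\mathcal A}\prod_{j\in S}k_M(\beta_jt)^4\,dt\ls(TM)^\epsilon\,TM^{-2-2/\nu}.
\end{equation}
For $t\in\mathcal A$ let $q_j$ attain the maximum in $k_M(\beta_jt)$, and let $a_j$ be the integer nearest to $q_j\beta_jt$. Then $|q_j\beta_jt-a_j|\leq2/M$, so $a_j\neq0$. Localize dyadically to $q_j\sim Q_j$ and $1+M^2|\beta_jt-a_j/q_j|\sim D_j$. There are $O(\log^6(2M))$ cases. With $Q=\prod_SQ_j$, the integrand is $\sim(Q\prod_SD_j)^{-2}$.

Put $\eta=QM^{-2}\max_SD_j$. If $\eta>1$, the integrand is $O(M^{-4})$, which suffices. Otherwise consider the nonzero integers $n_j=a_j\prod_{l\in S\setminus\{j\}}q_l$. They satisfy $|n_j|\ls TQ$ and $|n_i\beta_j/\beta_i-n_j|\ls\eta$. The possible values of $n_i$ are therefore $\gtrsim\eta^{-1/\nu}$ apart from each other and from $0$, so there are $O(TQ\eta^{1/\nu})$ of them. Each leaves $O(1)$ choices for the other $n_j$, and then $O((TM)^\epsilon)$ choices for $(q_j,a_j)_{j\in S}$ by the divisor bound. These confine $t$ to an interval of length $O(M^{-2}\min_SD_j)$. Multiplying the bounds and using $\nu\geq1$ gives \eqref{L4}.

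If $|S|=2$, then \eqref{L2} follows from \eqref{L4}, \eqref{k4} and Cauchy--Schwarz. If $|S|=3$, use $\int\kappa_M^2\leq(\int\kappa_M^4)^{1/4}(\int\kappa_M^{4/3})^{3/4}$, and bound the last integral by $TM^{-2+\epsilon}$ using \eqref{k4} and H\"older's inequality.
\end{proof}

\subsection{Global well-posedness in $H^1$}
We use the following result of Ionescu and Pausader \cite[Theorem 6.1 and Proposition 3.3]{IP}, whose argument was extended to all rectangular tori by Strunk \cite{Str}; see also \cite{Kw}. Here $X^1$ is the space of \cite{HTT}.

\begin{prop}\label{gwp}
Data in $H^1(\T^3_\lambda)$ with energy at most $E_0$ give rise to a unique global solution of \eqref{nls}, continuous in $H^1$ and locally in $X^1$. It conserves mass and energy, and $\|u\|_{X^1(J)}\leq C(\lambda,E_0)$ whenever $|J|\leq2$.
\end{prop}

We need only $\|u(t)\|_{H^1}\ls1$ and the following consequence of the $X^1$ bound and \eqref{str}:
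\begin{equation}\label{X1}
\sum_K\big(K^{\frac5r-\frac12}\|P_Ku\|_{r,J}\big)^2\ls1,\qquad r>10/3.
\end{equation}

\begin{lem}\label{local}
Let $|J|\leq2$.
\begin{enumerate}
\item $\int_Ja^4\,dt\ls1$. Also $\|e^{it\Delta}f\|_{L^4_tL^\infty_x(J)}\ls\|f\|_{H^1}$.
\item $\|P_Ku\|_{r,J}\ls K^{\frac12-\frac5r}c_K$ for $10/3<r\leq\infty$. Moreover $c_K\ls1$, and $c_K\leq(K/L)c_L$ for $K\geq L$.
\item If the weights $\omega_K\geq0$ satisfy $\omega_K\ls\omega_{\max(1,K/16)}$, then for any $t_1\in J$,
\[\sum_K\omega_K^2c_K^2\ls\sum_K\omega_K^2y_K(t_1)^2.\]
In particular $\sup_J\|u\|_{H^s}^2\ls\sum_KK^{2(s-1)}c_K^2\ls\|u(t_1)\|_{H^s}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{X1} and Bernstein's inequality, $\|P_Ku\|_{L^r_tL^\infty_x}\ls K^{\frac12-\frac2r}\gamma_K$ for $r=\frac72,4,\frac{14}3$, with $\sum\gamma_K^2\ls1$. Expand $a^4$ over frequencies $K_1\leq\dots\leq K_4$ and use the time exponents $\frac{14}3,4,4,\frac72$. This gives $\int_Ja^4\ls\sum(K_1/K_4)^{1/14}\prod_j\gamma_{K_j}\ls1$. The same proof applies to linear solutions.

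Since $P_{>K}F(P_{\leq K/16}u)=0$, we have
\[\|P_{>K}F(u)\|_2\ls a^4\|P_{>K/16}u\|_2.\]
As $P_K=P_KP_{>K/4}$, part (2) follows from Duhamel's formula, \eqref{str} and part (1). The same inequality gives $y_K(t)\leq y_K(t_1)+C|\int_{t_1}^ta^4y_{\max(1,K/16)}|$. Take the weighted $\ell^2$ norm over $K\leq K_0$, apply Gronwall's inequality and let $K_0\to\infty$ to get (3).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{all}}\label{upper}

\subsection{Increment of energy}
Fix a smooth concave function $\mu$ on $[0,\infty)$ with $\mu(r)=r$ for $r\leq1$ and $\mu(r)=2$ for $r\geq3$. Let $\mu_L(\xi)=L^2\mu(|\xi|^2/L^2)$, which is nondecreasing in $L$. Let $\I$ be the multiplier with symbol $\mu_L(\xi)^{1/2}/|\xi|$, which equals $1$ for $|\xi|\leq L$. We measure the energy above frequency $L$ by
\[\E_L(t)=\int_t^{t+1}\big(\|\nabla u\|_2^2-\|\nabla\I u\|_2^2\big)\,dt'=\int_t^{t+1}\la(-\Delta-\mu_L(D))u,u\ra\,dt'.\]
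Throughout this section, $10/3<p\leq7/2$ and $1/p+1/q=1/3$. Note that $1/2-5/q>1/4$.

\begin{prop}\label{incre}
Let $L\geq32$, $J=[t,t+2]$, $w=P_{>L/32}u$ and $\V_r=\sum_K\min(1,L/K)\|P_Ku\|_{r,J}$. Then
\begin{multline}\label{flux}
|\E_L(t+1)-\E_L(t)|\ls L^{\frac52-\frac5p}\|w\|_{p,J}^2\V_q^3\\+\|w\|_{5,J}^5\big(L^2\|P_{\leq2L}u\|_{\infty,J}+\V_\infty^5\big)+L^{-2}c_L^2.
\end{multline}
\end{prop}

\begin{proof}
Let $v=u-w$ and $U=\I u=v+\I w$. The frequencies of $v$ are at most $L/16$. We have
\[\|\nabla u\|_2^2-\|\nabla U\|_2^2=2(E[u]-E[U])-\tfrac13\big(\|u\|_6^6-\|U\|_6^6\big).\]
Expand the last bracket around $v$. The linear terms cancel because $\I F(v)=F(v)$. So the bracket is $O(a^4\|w\|_2^2)$, and its integral over $J$ is $O(L^{-2}c_L^2)$. It remains to integrate over $J$ the quantity
\[|\partial_tE[U]|=|\im\la-\Delta U+F(U),R\ra|,\qquad R=\I F(u)-F(U).\]

Introduce the majorants
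\begin{align*}
f&=|w|+|\I w|+L^{-1}|\nabla\I w|+L^{-2}|\mu_L(D)w|,\\
g_0&=|v|+L^{-2}|\Delta v|+|(2-L^{-2}\mu_L(D))w|,\qquad g=g_0+|\I w|,\\
h&=Lf+|\nabla v|+L^{-1}|\Delta v|+L^{-1}g^5.
\end{align*}
Standard multiplier bounds and Lemma \ref{local}(2) give $\|f\|_{r,J}\ls\|w\|_{r,J}$ for $1<r<\infty$, as well as
\[\|g_0\|_{\infty,J}\ls\|P_{\leq2L}u\|_{\infty,J},\qquad\|g\|_{r,J}\ls\V_r,\qquad\|h\|_{p,J}\ls L^{\frac32-\frac5p}.\]
By H\"older's inequality, the following integrands are thus \emph{acceptable}, in the sense that their spacetime integrals are bounded by the right side of \eqref{flux}:
\[Lf^2g^3h,\qquad L^2f^5g_0,\qquad\|g\|_{\infty,J}^5f^5.\]
Hence so are $L^2f^3g^3$, $f^2g^8$ and $L^2f^jg_0^{6-j}$ for $3\leq j\leq5$.

Write $F(v+w)=\sum_{j=0}^5F_j(v,w)$, where $F_j$ has degree $j$ in $(w,\bar w)$. Then $R=\sum_{j\geq1}R_j$ with $R_j=\I F_j(v,w)-F_j(v,\I w)$.

(1) \emph{The term $R_1$.} We have $R_1=[\I,V]w+[\I,W]\bar w$, where $V=3|v|^4$ and $W=2|v|^2v^2$ have frequencies at most $L/4$. So $R_1$ has no frequencies below $3L/4$, and it is orthogonal to $\Delta v$ and $F(v)$.

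Only the pieces $P_Kw$ with $K\geq L/2$ contribute to $R_1$. For each of them, $\I$ may be replaced by convolution with a kernel $G_K$ satisfying $\int|x||G_K|\ls LK^{-2}$. On frequencies $O(K)$, the operator $\Delta\I$ has norm $O(KL)$ on $L^{p'}$. Summing in $K$, we get, with $1/r=1/p+3/q$,
\[\int_J|\la\Delta\I w,R_1\ra|\ls L\|w\|_{p,J}^2\big(\|\nabla V\|_{r,J}+\|\nabla W\|_{r,J}\big)\ls L\|w\|_{p,J}^2\|h\|_{p,J}\V_q^3.\]

(2) \emph{The terms $\la\Delta U,R_j\ra$, $j\geq2$.} Since $\I v=v$, the term $\la\Delta v,R_j\ra$ has integrand $O(|\Delta v|f^j|v|^{5-j})$. This is $O(Lf^2g^3h)$ if $j=2$ and $O(L^2f^jg_0^{6-j})$ otherwise. After one integration by parts, $\la\Delta\I w,F_j(v,\I w)\ra$ has integrand $O(L^2f^3g^3+Lf^2g^3h)$. Finally,
\[\la\Delta\I w,\I F_j(v,w)\ra=-\la\mu_L(D)w,F_j(v,w)\ra.\]
For $j\leq4$ the integrand is $O(L^2f^{j+1}g_0^{5-j})$. For $j=5$ we use $\im\la w,F(w)\ra=0$, the identity behind conservation of mass, to replace $\mu_L$ by $\mu_L-2L^2$. The integrand becomes $O(L^2f^5g_0)$.

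(3) \emph{The term $\la F(U),R\ra$.} For $j\geq2$, the integrand of $\la F(v),R_j\ra$ is $O(f^2g^8+g^5f^5)$. Let $H=F(U)-F(v)$, so that $|H|\ls\min(fg^4,g^5)$ and $R=\I(F(u)-F(v))-H$. Since $|F(u)-F(v)|\ls fg^4+f^5$ and $\I$ is bounded on $L^1$ and $L^2$,
\[|\la H,R\ra|\ls\|fg^4\|_2^2+\|g\|_\infty^5\|f\|_5^5.\]
All these contributions are acceptable.
\end{proof}

\begin{cor}\label{crit}
For dyadic $N\geq32$ let $\mathcal Z_N(J)=\sup_{t\in J}\sup_K\min(1,K/N)^{1/4}z_K(t)$. If $T\leq N^2$ and $\sum_{0\leq m\leq T}\mathcal Z_N([m,m+2])^{6-p}\ls1$, then
\[\sup_{0\leq t\leq T}\|u(t)\|_{H^s}\ls\|u(0)\|_{H^s}+N^{s-1}.\]
\end{cor}

\begin{proof}
Let $L\geq N$, $J=[m,m+2]$ and $\mathcal Z=\mathcal Z_N(J)\ls1$. Interpolation between $L^p$ and $L^\infty$ gives
\[\|P_Ku\|_{r,J}\ls K^{\frac12-\frac5r}\big(\max(1,L/K)^{1/4}\mathcal Z\big)^{1-p/r},\qquad r\geq p.\]
Therefore $\V_q^3\ls L^{\frac32-\frac{15}q}\mathcal Z^{6-p}$ and $\|P_{\leq2L}u\|_{\infty,J}\ls\V_\infty\ls L^{1/2}\mathcal Z$. Put $\tilde c_L=\sum_{K\geq L/16}(L/K)^{1/2}c_K$. Then $\|w\|_{p,J}\ls L^{\frac12-\frac5p}\tilde c_L$. Taking $2/p+3/r=1$, so that $r<10$, we also get
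\[\|w\|_{5,J}^5\leq\|w\|_{p,J}^2\|w\|_{r,J}^3\ls L^{-5/2}\tilde c_L^2\mathcal Z^{5-p}.\]
So \eqref{flux} is $O(\tilde c_L^2(\mathcal Z^{6-p}+N^{-2}))$.

Let $H(m)=N^{2(s-1)}+\sum_{L\geq N}L^{2(s-1)}\E_L(m)$. Lemma \ref{local}(3) and the energy bound show that $H(m)\sim N^{2(s-1)}+\|u(m)\|_{H^s}^2$ and $\sum_LL^{2(s-1)}\tilde c_L^2\ls H(m)$. Hence
\[H(m+1)\leq\big(1+C\mathcal Z^{6-p}+CN^{-2}\big)H(m),\]
and iteration finishes the proof.
\end{proof}

\subsection{Long time bounds on Diophantine tori}
Let $\delta<1/2$ be as in Lemma \ref{kernel}. For dyadic $N$ put
\[\rho_K=\max(1,N/K)^\delta,\qquad Z_N(t)=\sup_K\rho_K^{-1}z_K(t)\ls1.\]

\begin{prop}\label{rare}
Let $2<r<3$ and $0<\gamma<r\delta/3$. For all $N,T\geq1$,
\[\sum_{0\leq m\leq T}\ \sup_{[m,m+1]}Z_N^r\ls1+TN^{-\gamma}.\]
\end{prop}

\begin{proof}
Write $Z=Z_N$ and
\[\hat z_M=\min(1,\rho_MZ),\qquad b_M=\min(a,M^{1/2}\hat z_M).\]
Then $z_K\ls\max(1,M/K)^\delta\hat z_M$. Since $\delta<1/2$, it follows that $\|P_{\leq M}u\|_\infty\ls b_M$. Note also that $b_M^2\leq ab_M$ and $b_M^2\leq M\hat z_M$. Let
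\[\ell_L(t)=L^{-1/2}\|e^{it\Delta}P_Lu(0)\|_\infty,\qquad\ell=\sup_L\rho_L^{-1}\ell_L.\]

\emph{Step 1: testing against the kernel.} Let $\Lambda$ be a large dyadic number. We claim that for all $L$ and $t_0\geq0$,
\begin{multline}\label{key}
z_L(t_0)\leq\ell_L(t_0)+C\sum_{M\leq L/\Lambda}\Big(\frac ML\Big)^{\frac12}\big(\hat z_M(t_0)+\kappa_M(t_0)\hat z_M(0)\big)\\+C_\Lambda\sum_{M\leq L}\Big(\frac ML\Big)^{\frac12}\mathcal J_M,
\end{multline}
where $C$ is independent of $\Lambda$ and
\[\mathcal J_M=\int_0^{t_0}\kappa_M(t_0-t)\big(Mab_M+a^4\hat z_M\big)(t)\,dt.\]

Let $v=P_{\leq L/\Lambda}u$ and $w=u-v$. Write
\[F(u)=F(v)+Vw+W\bar w+R,\qquad V=3|v|^4,\quad W=2|v|^2v^2,\]
so that $|R|\ls|w|^2|v|^3+|w|^5$. The spatial mean $\omega(t)$ of $V$ is $O(1)$. Fix $x_0$, and let $\psi$ solve $(i\partial_t+\Delta-\omega)\psi=0$ with $\psi(t_0)=P_L\delta_{x_0}$. Both $v$ and $F(v)$ are orthogonal to $\psi$, so
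\begin{equation}\label{duh}
|P_Lu(t_0,x_0)|\leq L^{1/2}\ell_L(t_0)+\Big|\int_0^{t_0}\la(V-\omega)w+W\bar w+R,\psi\ra\,dt\Big|.
\end{equation}
Below, $\kappa_M$ is evaluated at $t_0-t$.

We have $\int|w|^2|v|^3\ls_\Lambda L^{-2}b_L^3$. Since $\|P_Ku\|_3\ls K^{-1/2}$ and $\|P_Ku\|_4\ls K^{-1/4}z_K^{1/2}$, also
\[\int|w|^5\ls\min(a^2\|w\|_3^3,\,a\|w\|_4^4)\ls_\Lambda L^{-3/2}ab_L.\]
By \eqref{weyl}, $\|\psi\|_\infty\ls L^3\kappa_L$. So $R$ contributes $O_\Lambda(L^{1/2}\mathcal J_L)$ to \eqref{duh}.

Next write $V=\sum_{M\leq L/\Lambda}V_M$ with $V_M=3|P_{\leq M}u|^4-3|P_{\leq M/2}u|^4$, and similarly for $W$. These pieces have frequencies at most $8M$. From $\|P_Mu\|_2\ls M^{-1}$, $\|\partial_tP_{\leq M}u\|_2\ls M$ and $\|P_{\leq M}u\|_6\ls1$ we obtain
\begin{equation}\label{VM}
M^2\|V_M\|_{3/2}+\|\partial_tV_M\|_{3/2}\ls Mb_M^2,
\end{equation}
and the same for $W_M$.

Fix $M$. Using a smooth partition of unity in frequency, write $\psi=\sum_\zeta\psi_\zeta$, where $\zeta\in M\Gamma$, $|\zeta|\sim L$, and $\psi_\zeta$ has frequencies within $O(M)$ of $\zeta$. By \eqref{weyl}, $\|\psi_\zeta\|_\infty\ls M^3\kappa_M$. The same bound holds after applying the multipliers $|\xi-\zeta|^2/M^2$ or $(|\xi|^2-|\zeta|^2)/(ML)$. Let $u_\zeta$ be the Fourier restriction of $u$ to $|\xi-\zeta|\leq C_1M$, with $C_1$ a large constant and $\Lambda\gg C_1$. In the $\ell^2_\zeta L^2_x$ norm, $u_\zeta$ is $O(L^{-1})$, and the corresponding restrictions of $F(u)$ are $O(L^{-1}a^4)$.

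Let $V_M^0$ be $V_M$ minus its mean, and let $G_\zeta=u_\zeta\bar\psi_\zeta$. Then $\la V_M^0w,\psi\ra=\sum_\zeta\int V_M^0G_\zeta$. Put $X_\zeta=\partial_t+2\zeta\cdot\nabla$. On linear solutions $X_\zeta$ has symbol $i|\zeta|^2-i|\xi-\zeta|^2$, and the constants $i|\zeta|^2$ cancel in $X_\zeta G_\zeta$. Thus
\begin{equation}\label{G}
\|G_\zeta\|_{\ell^2L^2}\ls L^{-1}M^3\kappa_M,\qquad\|X_\zeta G_\zeta\|_{\ell^2L^2}\ls L^{-1}M^3\kappa_M(M^2+a^4).
\end{equation}
With $\Phi_\zeta=(M^2+2\zeta\cdot\nabla)^{-1}V_M^0$, integration by parts gives
\begin{equation}\label{nf}
\int V_M^0G_\zeta=\frac d{dt}\int\Phi_\zeta G_\zeta+\int\big(M^2\Phi_\zeta-\partial_t\Phi_\zeta\big)G_\zeta-\int\Phi_\zeta X_\zeta G_\zeta.
\end{equation}
For $0<|\xi|\leq8M$, summing first along the axis on which $\xi$ has its largest coordinate, we find
\[\sum_\zeta\frac1{M^4+4(\zeta\cdot\xi)^2}\ls\Big(\frac LM\Big)^2\frac1{M^3|\xi|}.\]
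By the embedding $L^{3/2}\subset H^{-1/2}$ and \eqref{VM}, it follows that
\begin{equation}\label{Phi}
M^2\|\Phi_\zeta\|_{\ell^2L^2}+\|\partial_t\Phi_\zeta\|_{\ell^2L^2}\ls LM^{-3/2}b_M^2.
\end{equation}
Integrate \eqref{nf} in time, sum in $\zeta$, and use \eqref{G} and \eqref{Phi}. The contribution of $V_M^0$ to \eqref{duh} is
\begin{equation}\label{contr}
\ls M^{1/2}\big(\hat z_M(t_0)+\kappa_M(t_0)\hat z_M(0)+\mathcal J_M\big).
\end{equation}

For $W_M$ we take instead
\[G_\zeta=\overline{u_{-\zeta}\psi_\zeta},\qquad X_\zeta=\partial_t-2i|\zeta|^2,\qquad\Phi_\zeta=\frac{W_M}{2i|\zeta|^2}.\]
Then \eqref{nf} holds with $W_M$ on the left and without the term $M^2\Phi_\zeta$. The second bound in \eqref{G} loses a factor $L/M$. On the other hand, \eqref{Phi} gains $(M/L)^{3/2}$, by \eqref{VM} and Bernstein's inequality, since there are $O((L/M)^3)$ values of $\zeta$. So \eqref{contr} holds again, and \eqref{key} follows.

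\emph{Step 2: Gronwall's inequality with short memory.} Divide \eqref{key} by $\rho_L$ and take the supremum in $L$. Since $\rho_M/\rho_L\leq(L/M)^\delta$, the terms $\hat z_M(t_0)$ contribute $O(\Lambda^{\delta-1/2})Z(t_0)$. We fix $\Lambda$ so that they can be absorbed into the left side.

Let $T\geq1$ and $t_0\leq T$, and insert \eqref{split}. For the first part of the kernel we use $Mab_M\leq\rho_MM^{3/2}aZ$, $\hat z_M\leq\rho_MZ$ and $\|M^{3/2}\la M^2t\ra^{-3/2}\|_{L^{4/3}}\ls1$. By Lemma \ref{local}(1), its contribution to $\mathcal J_M$ is $O(\rho_M\|aZ\|_{L^4[(t_0-\tau)_+,t_0]})$. For $\kappa_M^*$ we use $b_M\leq a$, $\hat z_M\leq1$ and \eqref{far}. Its contribution to $\mathcal J_M$ and to $\kappa_M(t_0)\hat z_M(0)$ is $O_\tau(T^{1+\epsilon}M^{-\delta})$. As $\rho_L^{-1}L^{-\delta}\leq N^{-\delta}$ and $Z(0)=\ell(0)$, we obtain for $0\leq t\leq T$
\begin{gather*}
Z(t)^4\leq C_2Y(t)^4+C_2\int_{(t-\tau)_+}^ta^4Z^4,\\
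Y(t)=\ell(t)+\mathbf 1_{t\leq1}\ell(0)+C_\tau T^{1+\epsilon}N^{-\delta},
\end{gather*}
with $C_2$ independent of $\tau$.

Let $A_0$ bound $\int a^4$ over unit intervals. Set $\sigma=4C_2A_0+4$, $\tau=(\log2)/\sigma$ and $\phi(t)=\exp(4C_2\int_0^ta^4-\sigma t)$. Then
\[C_2\int_{(t-\tau)_+}^ta^4\phi\leq\tfrac12\phi(t),\qquad\frac{\phi(t)}{\phi(t')}\ls e^{-4(t-t')}\quad(t'\leq t).\]
The first inequality gives $\sup_{[0,t]}Z^4/\phi\leq2C_2\sup_{[0,t]}Y^4/\phi$. The second then gives
\begin{equation}\label{memory}
Z(t)\ls\sup_{0\leq t'\leq t}e^{t'-t}\ell(t')+T^{1+\epsilon}N^{-\delta},\qquad0\leq t\leq T.
\end{equation}

\emph{Step 3: counting.} Choose points $(t_m,x_m)$ with $t_m\in[m,m+1]$, $0\leq m\leq T$. By \eqref{weyl}, the Gram matrix of the functions $L^{-3/2}e^{-it_m\Delta}P_{\leq2L}\delta_{x_m}$ has entries $O(\kappa_L(t_m-t_{m'}))$. By Lemma \ref{kernel} and Schur's test, its norm is $O(1+T^{1+\epsilon}L^{-\delta})$. Hence
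\[\sum_{m\leq T}\sup_{[m,m+1]}\ell^2\ls\sum_L\rho_L^{-2}(1+T^{1+\epsilon}L^{-\delta})L^2\|P_Lu(0)\|_2^2\ls1+T^{1+\epsilon}N^{-\delta}.\]

Let $0<\eta\ls1$ and $\delta'=\delta/(1+\epsilon)$. Suppose $1\leq T\leq c\eta N^{\delta'}$ with $c$ small. By the last estimate, \eqref{memory} and Young's inequality, only $O(\eta^{-2})$ of the intervals $[m,m+1]\subset[0,T]$ have $\sup Z\geq\eta$. We may restart the argument at any time. So for arbitrary $T\geq1$ the number of such intervals is
\[\ls\min\big(T,\ \eta^{-2}+\eta^{-3}TN^{-\delta'}\big),\]
which is also trivially true when $c\eta N^{\delta'}<1$. Multiplying by $\eta^r$ and summing over dyadic $\eta$ gives $O(1+TN^{-r\delta'/3})$. It remains to take $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=6-p$ and $\gamma=1/A$. As $p\to10/3$ we have $r\to8/3$. So the hypothesis on $A$ lets us choose $p$ and $\delta$ with $\gamma<r\delta/3$. Since $\mathcal Z_N(J)\leq\sup_{K\leq N}(K/N)^{1/4}\sup_JZ_K$ and $\gamma<r/4$, Proposition \ref{rare} gives
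\[\sum_{0\leq m\leq T}\mathcal Z_N([m,m+2])^r\ls\sum_{K\leq N}(K/N)^{r/4}(1+TK^{-\gamma})\ls1+TN^{-\gamma}.\]
For $T\geq1$ apply Corollary \ref{crit} with $N\sim32T^A$. Times $t\leq1$ are covered by Lemma \ref{local}(3). Finally, almost every $\lambda$ satisfies the condition in case (2) for every $\nu>1$, by the Borel--Cantelli lemma.
\end{proof}

\subsection{Arbitrary tori: a barrier argument}

\begin{proof}[Proof of Theorem \ref{all}]
Let $\alpha=\min(s-1,1/8)$ and $N_0^{s-1}=1+\|u(0)\|_{H^s}$. There is $C_0\geq1$ such that $\E_L(t)\leq C_0$ for all $t$, and $\E_L(t)\leq C_0\min(1,N_0/L)^\alpha$ for $0\leq t\leq1$. Let $D$ be a large constant, let $0<\varepsilon\leq D^{-4/3}$, and define
\[X_L(t)=\Big(\frac{N_0}L\Big)^\alpha\exp\Big(\frac{2C_0}\varepsilon+D\varepsilon^{3/4}t\Big),\qquad B_L(t)=\varepsilon\log(1+X_L(t)).\]
We claim that $\E_L(t)<B_L(t)$ for all $L$ and all $t\geq0$.

By concavity of the logarithm, $B_L\geq2C_0\min(1,N_0/L)^\alpha$, so the claim holds for $t\leq1$. On a compact time interval it also holds for all large $L$, since there $\E_L=O(L^{-2(s-1)})$. If the claim fails, there is thus a first time $t_*>1$ at which $\E_L(t_*)=B_L(t_*)$ for some $L$. From $B_L(t_*)\leq C_0$ we get $L^\alpha\geq e^{C_0/\varepsilon}$. In particular $L\geq32$ and $L^{-2}\leq\varepsilon$.

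Put $b=\varepsilon X_L(t_*)/(1+X_L(t_*))\leq\varepsilon$. At time $t_*$,
\[\E_K-\E_L\leq B_K-B_L\leq b(L/K)^\alpha,\qquad K\leq L.\]
For $K\leq L/2$ we have $\mu_L-\mu_K\geq2K^2$ on $|\xi|\geq2K$. Therefore
\[\int_{t_*}^{t_*+1}y_K^2\,dt\ls b(L/K)^\alpha\]
for $128\leq K\leq L$. This also holds for $K<128$, because $1\leq B_1-B_L\leq bL^\alpha$. Apply Lemma \ref{local}(3) on $J=[t_*-1,t_*+1]$, with $\omega_K=(K/L)^{1/8}\mathbf 1_{K\leq L}$ and a suitable $t_1\in[t_*,t_*+1]$. Together with Lemma \ref{local}(2), and with $y=b^{1/2}$, this gives
\[c_K\ls y(L/K)^{1/8}\quad(K\leq L),\qquad c_K\ls\min(1,yK/L)\quad(K\geq L).\]
Hence $\sum_{K\geq L}(L/K)^\theta c_K\ls y^\theta$ for $0<\theta<1$. Taking $p=7/2$ and $q=21$, we deduce
\begin{gather*}
\|w\|_{p,J}\ls L^{\frac12-\frac5p}y^{\frac{13}{14}},\qquad\V_q\ls L^{\frac12-\frac5q}y^{\frac{31}{42}},\qquad\|w\|_{5,J}\ls L^{-\frac12}y^{\frac12},\\
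\|P_{\leq2L}u\|_{\infty,J}\ls L^{\frac12}y,\qquad\V_\infty\ls L^{\frac12}y^{\frac12}.
\end{gather*}
So Proposition \ref{incre} gives
\[\E_L(t_*)-\E_L(t_*-1)\ls y^{7/2}+L^{-2}y^2\ls\varepsilon^{3/4}b,\]
with a constant independent of $D$. But the left side is at least $B_L(t_*)-B_L(t_*-1)\geq D\varepsilon^{3/4}b/3$. For large $D$ this is a contradiction, and the claim is proved.

Given $T\geq1$, take $\varepsilon=D^{-4/3}T^{-4/7}$. Then $\E_L(t)\leq(N_1/L)^\alpha$ for $t\leq T+2$, where $N_1=N_0\exp(CT^{4/7})$. Hence $\int_t^{t+1}y_K^2\ls\min(1,N_1/K)^\alpha$ for these $t$. Lemma \ref{local} with $\omega_K=(K/N_1)^{\alpha/4}$ now yields $z_K\ls(N_1/K)^{\alpha/4}$ on $[0,T+2]$. For $N\sim32N_1T^{4/\alpha}$ we get $\mathcal Z_N([0,T+2])\ls1/T$, and Corollary \ref{crit} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{fail}}\label{lower}

In this section capital letters need not be dyadic.

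\subsection{Growth for the resonant equation}
For functions on $\R$, consider
\begin{equation}\label{cr}
i\partial_\tau g=\mathcal Tg,\qquad\mathcal Tg=\int_\R e^{-i\sigma\partial_x^2}F(e^{i\sigma\partial_x^2}g)\,d\sigma.
\end{equation}
Let $O_\theta$ be the rotation of $\R^3$ by the angle $\theta$ about the axis $(1,1,1)$. With indices modulo $3$,
\[(O_\theta x)_j=\sum_k\sfc_{j-k}x_k,\qquad\sfc_l=\tfrac13+\tfrac23\cos(\theta-2\pi l/3).\]
These rotations include the cyclic permutations. Let $\Pi G=\frac1{2\pi}\int_0^{2\pi}G\circ O_\theta\,d\theta$. Hundertmark and Zharnitsky \cite{HZ} proved that $\|e^{i\sigma\partial_x^2}g\|_{L^6(\R^2)}^6=c_*\la\Pi g^{\otimes3},g^{\otimes3}\ra$ with $c_*=1/(2\sqrt3)$; see also \cite{Fe}. Differentiating this identity gives
\begin{equation}\label{hz}
\la\mathcal Tg,f\ra=c_*\la\Pi g^{\otimes3},f\otimes g\otimes g\ra.
\end{equation}

Let $\sfh_n$ be the normalized Hermite functions and $g_n=\la g,\sfh_n\ra$. The orthogonal projection $\Pi$ commutes with $-\Delta+|x|^2$. So \eqref{cr} conserves $\sum|g_n|^2$ and $\sum n|g_n|^2$. Moreover $\|\mathcal Tg\|\ls\|g\|_{L^2}^4\|g\|$ in each norm $(\sum\la n\ra^k|g_n|^2)^{1/2}$. Thus Schwartz data give global Schwartz solutions, which are smooth in $\tau$.

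\begin{prop}\label{inflate}
For every $s>1$ and $K>0$ there are a Schwartz solution $g\neq0$ of \eqref{cr} and a time $\tau_*>0$ with $\|g(\tau_*)\|_{\dot H^s}\geq K\|g(0)\|_{\dot H^s}$.
\end{prop}

We first prove a multilinear estimate. For $z\in\C^3$ write $z'=O_\theta z$.

\begin{lem}\label{multi}
Let $M\geq2$. Suppose $\fa:\C\to\C$ vanishes for $|z|\leq M/2$ and $|\nabla^2\fa|\ls M^{-2}$. Let $\Theta=\sum_j(\fa(z_j)-\fa(z_j'))$. Then for all $f_j,f_j'\geq0$,
\[\int_0^{2\pi}\!\!\int_{\C^3}|\Theta|\prod_{j=1}^3f_j(z_j)f_j'(z_j')\,dz\,d\theta\ls\frac{\log M}{M^5}\prod_{j=1}^3\|\la z\ra f_j\|_{L^2}\|\la z\ra f_j'\|_{L^2}.\]
\end{lem}

\begin{proof}
The rotations preserve $S=\sum z_j$, $\sum z_j^2$ and $\sum|z_j|^2$. We first show that
\begin{equation}\label{symbol}
|\Theta|\ls M^{-2}\big(|z_2z_3|+|z_2'z_3'|\big).
\end{equation}
Since $\fa(0)=0$, we have $\fa(z_2)+\fa(z_3)=\fa(z_2+z_3)+O(M^{-2}|z_2z_3|)$. Put $d=z_1-z_2-z_3$, and define $d'$ in the same way. Then $d^2-d'^2=4(z_2z_3-z_2'z_3')$. Up to an admissible error, $\Theta=\mathfrak b(d)-\mathfrak b(d')$, where $\mathfrak b(d)=\fa(\frac{S+d}2)+\fa(\frac{S-d}2)$. The function $\mathfrak b$ is even, so $|\nabla\mathfrak b(d)|\ls M^{-2}|d|$. Changing the sign of $d'$ if necessary, we may assume $|d-d'|\leq|d+d'|$. Then $|\mathfrak b(d)-\mathfrak b(d')|\ls M^{-2}|d-d'||d+d'|$, which proves \eqref{symbol}.

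After relabelling cyclically, and exchanging the two triples if necessary, we may assume that $z_1$ and $z_1'$ are the largest in their triples and that $\max(|z_2|,|z_3|)\leq\max(|z_2'|,|z_3'|)$. Localize dyadically to $|z_1|\sim|z_1'|\sim m\gtrsim M$ and $\max(\la z_2\ra,\la z_3\ra)\sim m'\ls m$. By \eqref{symbol},
\[|\Theta|\prod_j\la z_j\ra^{-1}\la z_j'\ra^{-1}\ls M^{-2}m^{-2}m'^{-1}.\]
So, summing over $m'$ and $m$, it suffices to prove
\begin{equation}\label{bil}
\iint_{|z_1|\sim m,\ |z_2|,|z_3|\ls m'}\ \prod_jf_j(z_j)f_j'(z_j')\,dz\,d\theta\ls\frac{m'}m\prod_j\|f_j\|_{L^2}\|f_j'\|_{L^2}.
\end{equation}

If $m'\sim m$, this is Cauchy--Schwarz. Let $m'\ll m$. Permuting the $f_j'$ cyclically and exchanging the indices $2$ and $3$, we reduce to $0\leq\theta\leq\pi/3$. There $\sfc_0\geq2/3$, and the functions $\sfc_1$ and $\sfc_2/\sfc_0$ of $\theta$ have nonvanishing derivatives. Apply Cauchy--Schwarz, with $f_1f_2'f_3$ in one factor and $f_1'f_2f_3'$ in the other.

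In the first factor use the variables $(z_1,z_2',z_3)$, and in the second $(z_1',z_2,z_3')$. Both changes of variables have Jacobian $\sfc_0^2$. On the domain of integration, $|z_1'|\sim m$ and
\[|z_2'-\sfc_1z_1|\ls m',\qquad|z_3'-(\sfc_2/\sfc_0)z_1'|\ls m'.\]
In each factor one of these inequalities confines $\theta$ to a set of measure $O(m'/m)$. This proves \eqref{bil}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inflate}]
We use the Bargmann transform
\[\B g(z)=\pi^{-3/4}e^{-|z|^2/2}\int_\R e^{-z^2/2+\sqrt2zx-x^2/2}g(x)\,dx.\]
It is an isometry into $L^2(\C)$, and $\B\sfh_n=(\pi n!)^{-1/2}z^ne^{-|z|^2/2}$. Its threefold tensor power commutes with composition by $O_\theta$. The marginal of $|\B g|^2$ in $\im z$ is a rescaled Gaussian average of $|\hat g|^2$, so
\begin{equation}\label{marg}
\int|\im z|^{2s}|\B g|^2\ls\|g\|_{H^s}^2.
\end{equation}

Let $M\to\infty$, $\delta=M^{-(1+s)/2}$ and $\epsilon=\delta M\to0$. Take
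\[g(0)=\sfh_0+\delta\,\sfh_0(\cdot-\sqrt2M).\]
Then $\|g(0)\|_{H^s}\ls1$, and $|\B\sfh_0(\cdot-\sqrt2M)|^2=\pi^{-1}e^{-|z-M|^2}$. Write $g=g_0\sfh_0+r$. The conservation laws give $\sum n|g_n|^2=\epsilon^2$. Hence, for all $\tau$,
\begin{equation}\label{apriori}
\begin{gathered}
\|\la z\ra\B r\|_{L^2}\ls\epsilon,\qquad|g_0|^2=1+O(\epsilon^2),\\
\sum_{n\geq M^2/4}|g_n|^2+\int_{|z|\geq M/2}|\B g|^2\ls\delta^2.
\end{gathered}
\end{equation}

Let $\omega_n=\frac1{2\pi}\int_0^{2\pi}\sfc_0^n\,d\theta$. By Laplace's method there is $c_\sharp>0$ such that
\[3c_*(\omega_n-\omega_{n+1})=(c_\sharp+o(1))n^{-3/2}\qquad(n\to\infty).\]
Fix a small $\eta>0$ and a smooth function $0\leq\chi\leq1$ supported in $[1-\eta,1+\eta]$, with $\chi(1)=1$. For $0\leq\tau\leq\tau_*:=\pi M^3/(2c_\sharp)$ define
\[\fa(\tau,z)=\chi\Big(\frac{|z|}M\Big)\frac z{|z|}e^{ic_\sharp\tau|z|^{-3}},\qquad\mathcal O(\tau)=\int\fa\,|\B g|^2=\la\mathsf Ag,g\ra,\]
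where $\mathsf A=\B^*\fa\B$. We will show that
\begin{equation}\label{almost}
\mathcal O'(\tau)=o(\delta^2M^{-3})\qquad\text{uniformly on }[0,\tau_*].
\end{equation}

In polar coordinates one finds $\mathsf A\sfh_n=\alpha_n\sfh_{n+1}$, where
\[\alpha_n=\frac1{\sqrt{n!(n+1)!}}\int_0^\infty\chi(\sqrt t/M)\,e^{ic_\sharp\tau t^{-3/2}}t^{n+\frac12}e^{-t}\,dt=O(1).\]
The weight $t^{n+1/2}e^{-t}$ concentrates at $t=n+O(\sqrt n)$. So $\alpha_n$ and $\partial_\tau\alpha_n$ are $O(e^{-cM^2})$ for $n<M^2/4$, while
\begin{equation}\label{alpha}
\partial_\tau\alpha_n=ic_\sharp n^{-3/2}\alpha_n+O(M^{-4}),\qquad n\geq M^2/4.
\end{equation}

Let $G=g^{\otimes3}$, and let $\mathbf A$ be the sum of the three copies of $\mathsf A$ acting on the tensor factors. By \eqref{hz},
\[\mathcal O'=\la(\partial_\tau\mathsf A)g,g\ra+\frac{ic_*}3\la[\Pi,\mathbf A]G,G\ra.\]
Write $G=\sum_{j=0}^3G_j$, where $G_j$ contains $j$ factors $r$. Then
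\[\la[\Pi,\mathbf A]G_j,G_k\ra=\frac1{2\pi}\iint\Theta\,\B G_j(z)\,\overline{\B G_k(z')}\,dz\,d\theta.\]
By Lemma \ref{multi} and \eqref{apriori}, the terms with $j+k\geq3$ are $O(\epsilon^3M^{-5}\log M)$, which is $o(\delta^2M^{-3})$. The terms with $j=0$ or $k=0$ are $O(e^{-cM^2})$, because $\Pi G_0=G_0$, $\mathsf A^*\sfh_0=0$ and $\mathsf A\sfh_0=O(e^{-cM^2})$.

It remains to treat $j=k=1$. In the Bargmann representation one sees that
\[\la\Pi(\sfh_n\otimes\sfh_0\otimes\sfh_0),\sfh_{n'}\otimes\sfh_0\otimes\sfh_0\ra=\omega_n\mathbf 1_{n=n'}.\]
By cyclic symmetry, all nine positions of the two factors $r$ give the same contribution. Hence
\[\mathcal O'=\sum_{n\geq1}\Big(\partial_\tau\alpha_n-3ic_*|g_0|^4(\omega_n-\omega_{n+1})\alpha_n\Big)g_n\bar g_{n+1}+o(\delta^2M^{-3}).\]
Now \eqref{almost} follows from \eqref{apriori} and \eqref{alpha}.

Since $\mathcal O(0)=(1+o(1))\delta^2$, we conclude that $\mathcal O(\tau_*)=(1+o(1))\delta^2$. At time $\tau_*$ we have $|\operatorname{Re}\fa|\leq|\im z|/|z|+O(\eta)$ on the support of $\fa$. The constants in \eqref{apriori} do not depend on $\eta$, so for small $\eta$,
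\[\int_{|z|\geq M/2}|\im z|\,|\B g(\tau_*)|^2\gtrsim\delta^2M.\]
By H\"older's inequality, \eqref{apriori} and \eqref{marg}, $\|g(\tau_*)\|_{H^s}\gtrsim\delta M^s=M^{(s-1)/2}$. This tends to infinity while the $L^2$ norm stays bounded.
\end{proof}

\subsection{Approximation on the torus}
Fix $s$, $A$ and $K$, and let $g$ and $\tau_*$ be given by Proposition \ref{inflate}. Fix a real $b\in C_c^\infty(\R^2)$, independent of $K$, that equals $1$ on the unit disc. For $y=(y_1,y')\in\R\times\R^2$ put
\[\phi(\tau,y)=b(y')\,g\big(\tau b(y')^4,y_1\big).\]
Then $i\partial_\tau\phi=\mathcal T\phi$, where $\mathcal T$ acts in $y_1$, and
\begin{equation}\label{ratio}
\||\partial_1|^s\phi(\tau_*)\|_{L^2}\geq cK\||\partial_1|^s\phi(0)\|_{L^2}>0
\end{equation}
with $c$ depending only on $b$. From now on implicit constants may depend on $\phi$ and $\tau_*$.

Fix an integer $d\geq100$ with $d(s-1)>9A+2$. Since $\lambda$ is not Diophantine, there are arbitrarily large integers $n$, and integers $p_1=n,p_2,p_3$, with $|n\beta_j/\beta_1-p_j|\leq n^{-1000d}$. Set
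\[R=n^{100},\qquad N=R^d,\qquad P=n/\beta_1,\qquad\alpha=N^{1/2}R^{-2}.\]
Let $\tilde\Delta=\sum_j\frac{p_j}{P\beta_j}\partial_j^2$. Its coefficients are $1+O(N^{-10})$. The group $S(t)=e^{it\tilde\Delta}$ multiplies the Fourier mode with index $m\in\Z^3$ by $e(-\frac tP\sum p_jm_j^2)$, so it has period $P$.

For Schwartz $\psi$, let $\mathcal P\psi$ be the periodization of $\alpha\psi(Nx_1,Nx'/R)$. We use the norm $\|f\|_*=\|\nabla f\|_2+N\|f\|_2$, for which $\|\mathcal P\psi\|_*\ls R^{-1}$.

\begin{lem}\label{period}
There is a number $h\in[R^{-8},R^{-4}]$ with the following property. Let $\psi$ range over a bounded set of Schwartz functions, and put $U=S(t)\mathcal P\psi$ and $\mathfrak m(t)=\|U\|_\infty+N^{-1}\|\nabla U\|_\infty$. Then
\[\int_0^P\mathfrak m^4\,dt\ls h,\qquad\Big\|\int_0^PS(-t)F(U)\,dt-h\,\mathcal P\mathcal T\psi\Big\|_*\ls hR^{-3}\log R.\]
\end{lem}

\begin{proof}
Let $\theta=t/P\in\R/\Z$. The major arcs are the disjoint intervals $|\theta-a/r|\leq R^4N^{-2}$, where $a/r$ is reduced and $r\leq R^2$. Outside them $k_{N/R}(\theta)\leq R^{-1}$. By \eqref{weyl} and the inequality $k_M(p\theta)\leq p^{1/2}k_M(\theta)$, we have $\mathfrak m\ls\alpha n^{3/2}k_{N/R}(\theta)^3$. So by \eqref{k4}, the integral of $\mathfrak m^4$ outside the major arcs is
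\[\ls\alpha^4n^7R^{-8}(R/N)^2\log N\ls R^{-13}.\]
Since $\|F(U)\|_*\ls\mathfrak m^4R^{-1}$, these times are negligible in both estimates.

On the arc around $a/r$, write $t=Pa/r+\sigma N^{-2}$ with $|\sigma|\leq PR^4\leq R^5$. We recall the Talbot effect. If $\gamma_k$ are the Fourier coefficients of $m\mapsto e(-p_jam^2/r)$ on $\Z/r\Z$, then
\[|\gamma_k|^2=r^{-1}\sum_{l\in H}e\big((kl-p_jal^2)/r\big),\qquad H=\{l:r\mid2p_jal\}.\]
The summand is a character of $H$, so all nonzero $\gamma_k$ have the same modulus. Consequently $S(Pa/r)$ is a linear combination of distinct translations, by points of $\prod_j(\lambda_j/r)\Z$, whose coefficients all have the same squared modulus $\rho_{a/r}\leq1$. Also $\rho_0=1$.

Next, $S(\sigma N^{-2})\mathcal P\psi=\mathcal P\psi_\sigma$, where $\psi_\sigma=e^{i\sigma\mathcal L}\psi$, $\mathcal L=\partial_1^2+R^{-2}\tilde\Delta'$, and $\tilde\Delta'$ is the $y'$ part of $\tilde\Delta$. The functions $\psi_\sigma$ and $e^{-i\sigma\mathcal L}F(\psi_\sigma)$, with all their derivatives, are $O_k((1+|y|/R^5)^{-k})$ for every $k$. The translates are $\gtrsim N/R^3$ apart in the variable $y$, so they overlap only by $O(N^{-100})$. Moreover, every derivative of $e^{i\sigma\partial_1^2+i\sigma'\tilde\Delta'}\psi$ is $O(1)$ in $L^2$ and $O(\la\sigma\ra^{-1/2})$ in $L^\infty$, uniformly in $\sigma'$. Thus, up to errors $O(N^{-100})$,
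\[\mathfrak m^4\ls\rho_{a/r}^2\alpha^4\la\sigma\ra^{-2},\qquad S(-t)F(U)=\rho_{a/r}^2\alpha^4\,\mathcal P\big[e^{-i\sigma\mathcal L}F(\psi_\sigma)\big].\]
We define $h=\alpha^4N^{-2}\sum\rho_{a/r}^2=R^{-8}\sum\rho_{a/r}^2$, where the sum has at most $R^4$ terms. The first estimate follows.

The bounds just stated show that $e^{-i\sigma\mathcal L}F(\psi_\sigma)$ differs from $e^{-i\sigma\partial_1^2}F(e^{i\sigma\partial_1^2}\psi)$ by $O(|\sigma|R^{-2}\la\sigma\ra^{-2})$ in $H^1(\R^3)$. Hence its integral over $|\sigma|\leq PR^4$ equals $\mathcal T\psi+O_{H^1}(R^{-2}\log R)$. For functions $f$ localized as above, $\|\mathcal Pf\|_*\ls R^{-1}\|f\|_{H^1}+N^{-100}$. This gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
Let $f_k=\mathcal P\phi(kh)$, and let $u$ solve \eqref{nls} with $u(0)=f_0$. Then $u$ is smooth and $E[u]\ls R^{-2}$. Put $e_k=\|u(kP)-f_k\|_*$. We show by induction that $e_k\leq R^{-5/2}$ for $kh\leq\tau_*$, provided $n$ is large.

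On $[kP,(k+1)P]$ let $U=S(t)f_k$ and $w=u-U$. Define
\[X=\sup_t\|w\|_*+P^{-1/4}\|w\|_{L^4_tL^\infty_x}.\]
We have $\|F(u)-F(U)\|_*\ls(\mathfrak m+\|w\|_\infty)^4\|w\|_*$. Exchanging $S(t)$ and $e^{it\Delta}$ in their action on $f_k$ or $F(U)$ costs $O(N^{-5})$. So Duhamel's formula and Lemmas \ref{local}(1) and \ref{period} give
\[X\ls e_k+hR^{-1}+(h+PX^4)X,\]
and the same holds on every initial subinterval. By continuity, $X\ls e_k+hR^{-1}\ls R^{-5/2}$. In particular $PX^4\leq h$.

Now use Duhamel's formula over the whole period, the second estimate of Lemma \ref{period}, and
\[\|f_{k+1}-f_k+ih\mathcal P\mathcal T\phi(kh)\|_*\ls h^2R^{-1}.\]
Since $e^{iP\Delta}$ preserves $\|\cdot\|_*$, we obtain
\[e_{k+1}\leq(1+Ch)e_k+ChR^{-3}\log R.\]
Therefore $e_k\ls R^{-3}\log R$ for $kh\leq\tau_*$, which closes the induction.

Let $k=\lfloor\tau_*/h\rfloor$ and $t=kP$, so that $t\leq R^9$ for large $n$. By convergence of Riemann sums, for Schwartz $\psi$,
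\[RN^{1-s}\|\mathcal P\psi\|_{H^s}\to c'\||\partial_1|^s\psi\|_{L^2}\qquad(n\to\infty),\]
with a constant $c'>0$. For each fixed $\Lambda$, the frequencies $|\xi|\leq\Lambda N$ of $u(t)-f_k$ have $H^s$ norm $O_\Lambda(N^{s-1}e_k)=o(R^{-1}N^{s-1})$. Letting $n\to\infty$ and then $\Lambda\to\infty$, we deduce from \eqref{ratio} that
\[\liminf_{n\to\infty}\frac{\|u(t)\|_{H^s}}{\|u(0)\|_{H^s}}\geq cK.\]
Finally, $\|u(0)\|_{H^s}\sim R^{d(s-1)-1}$ exceeds $t^A$ for large $n$. Since $K$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
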